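# Exponential gaps between filling length, free filling length and diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group whose free filling length function is linear and whose filling length function is exponential. We construct a second group whose isodiametric function is linear, whose filling length function is exponential, and whose Dehn function is doubly exponential. All these gaps are the largest possible. This solves both open problems in Bridson and Riley's *Free and fragmenting filling length*, the second of which is due to Gromov and Casson. It also answers a question of Stallings, by showing that the Cohen–Gersten double exponential theorem is sharp.

## 1. Introduction

A word is *null* over a finite presentation if it represents the identity. Its *filling length* FL is the least $L$ such that the corresponding loop can be contracted to its basepoint through based loops of length at most $L$. The *free filling length* FFL is defined in the same way without fixing the basepoint. The *fragmenting free filling length* FFFL also allows the loop to split. Area and IDiam denote the least area and the least intrinsic diameter of a van Kampen diagram for the word.

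Maximising over null words of length at most $n$ gives five functions of $n$. We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if $f\preceq g\preceq f$.

### Previous results

For every finite presentation there is a constant $C$ such that

$$\mathrm{FFFL}\le \mathrm{FFL}\le \mathrm{FL}\le C\,\mathrm{Area}+n,\qquad \mathrm{IDiam}\le \mathrm{FL},\qquad \mathrm{Area}\le C^{\mathrm{FFFL}};\tag{1}$$

see [BR, Theorem 3 and §2]. Moreover,

$$\mathrm{Area}(n)\preceq C^{C^{\mathrm{IDiam}(n)+n}},\qquad \mathrm{FL}(n)\preceq C^{\mathrm{IDiam}(n)+n}.\tag{2}$$

The first bound in (2) is the double exponential theorem of Cohen [C] and Gersten [Ge1]. The second follows from Gersten–Riley [GR, §4, Example 3 and Theorem 1].

Bridson and Riley [BR, Theorems 1 and 2] found a group containing a sequence of words with linear FFL and exponential FL. This does not separate the two *functions*: their group has $\mathrm{FFFL}(n)\simeq n$ and

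$$\mathrm{IDiam}(n)\simeq\mathrm{FFL}(n)\simeq\mathrm{FL}(n)\simeq 2^n.$$

They left two problems open.

1. Is there a finite presentation with $\mathrm{FL}\not\simeq\mathrm{FFL}$?
2. Is there a finite presentation with $\mathrm{FL}\not\simeq\mathrm{IDiam}$?

Problem 2 is from Gromov [Gr, §5C], who also attributes it to Casson. A related question of Stallings, recorded in [GR, §5], asks whether Area is always bounded by a single exponential of IDiam.

Frankel and Katz [FK] separated filling length from diameter for Riemannian discs, but their examples do not come from groups. Olshanskii [O] later realised a large class of functions as FFFL. Problem 2 is recorded as still open in [LNR], and I know of no earlier answer to any of the three questions.

### New results

Our convention is $[u,v]=uvu^{-1}v^{-1}$. Let $Q=\mathbb Z^4\rtimes F(b,c)$ be the group

$$Q=\left\langle a_1,a_2,z,t,b,c\ \middle|\ \begin{array}{l}[a_1,a_2]=1,\quad z,t\text{ central},\\ ba_1b^{-1}=a_2,\quad ba_2b^{-1}=a_1a_2,\\ ca_1c^{-1}=a_1,\quad ca_2c^{-1}=a_2z\end{array}\right\rangle .$$

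**Theorem A.** *The group*

$$G_1=\langle\, Q,r,s\mid [r,a_1],\ [r,a_2],\ [r,zt],\ [s,b],\ [s,c],\ [s,t],\ [r,s]\,\rangle$$

*satisfies*

$$\mathrm{FFFL}(n)\simeq\mathrm{FFL}(n)\simeq n,\qquad \mathrm{IDiam}(n)\simeq\mathrm{FL}(n)\simeq\mathrm{Area}(n)\simeq 2^n .$$

The second group is independent of the first, and we reuse some letters. It is generated by a letter $\tau$ and three alphabets

$$A=\{a,x,y,c\},\qquad A_1=\{a_1,x_1,y_1,c_1\},\qquad A_2=\{a_2,x_2,y_2,c_2\}.$$

**Theorem B.** *Let $G_2$ have these generators, relations saying that letters from different alphabets commute, and the relations*

$$yxy^{-1}=x^2,\qquad xax^{-1}=a^2,\qquad cac^{-1}=a,$$

$$\tau a_i\tau^{-1}=a_ia\quad(i=1,2),\qquad \tau g_1g_2\tau^{-1}=g_1g_2g\quad(g=x,y,c).$$

*Then*

$$\mathrm{IDiam}(n)\simeq n,\qquad \mathrm{FFFL}(n)\simeq\mathrm{FFL}(n)\simeq\mathrm{FL}(n)\simeq 2^n,\qquad \mathrm{Area}(n)\simeq 2^{2^n}.$$

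By (1) and (2), if any one of IDiam, FFFL, FFL, FL is linear, then all four are at most exponential. So the gaps are optimal. The theorems also complete the pairwise comparison of these four functions.

**Corollary C.** *Let $M,M'\in\{\mathrm{IDiam},\mathrm{FFFL},\mathrm{FFL},\mathrm{FL}\}$. Either $M\le M'$ follows from $\mathrm{FFFL}\le\mathrm{FFL}\le\mathrm{FL}$ and $\mathrm{IDiam}\le\mathrm{FL}$, or some finitely presented group has $M'(n)\simeq n$ and $M(n)\simeq2^n$.*

*Proof.* Use $G_1$ if $M'=\mathrm{FFL}$, use $G_2$ if $M'=\mathrm{IDiam}$, and use the group of [BR] if $M'=\mathrm{FFFL}$. ∎

## 2. Preliminaries

Words need not be reduced. We write $|w|$ for the length of a word and $\|g\|$ for the word norm of a group element. Constants $C$, and those implicit in $O(\cdot)$, depend only on the presentation. The parameter $m$ is always at least $1$.

Write $U\sim_L V$ if $U$ can be transformed into $V$, through words of length at most $L$, by free reductions, free expansions and applications of relators. Write $U\approx_L V$ if cyclic permutations are also allowed. Both relations are symmetric and transitive.

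By [BR, Proposition 2.3 and the paragraph before it], $\mathrm{FL}(w)$ is the least $L$ with $w\sim_L1$, and $\mathrm{FFL}(w)$ is the least $L$ with $w\approx_L1$. We use the following observations without comment.

* If $U\sim_LV$, then $XUY\sim_{L+|X|+|Y|}XVY$. (We never use the analogue for $\approx$.)
* Freely equal words satisfy $U\sim_{\max(|U|,|V|)}V$.
* Any equation from a fixed finite list of true equations can be applied using $O(1)$ extra letters.
* If $U=V$ holds in a subpresentation with linear FL, then $U\sim_{O(|U|+|V|)}V$, by way of $UV^{-1}V$.

To bound diameter we use the following subgroup of the free group on the generators:

$$N_D=\langle\, u\rho u^{-1}: \rho\text{ a relator},\ |u|\le D\,\rangle .$$

It need not be normal. Write $U\equiv_DV$ if $UV^{-1}\in N_D$. This is an equivalence relation, and

$$U\equiv_DV\ \Longrightarrow\ XUY\equiv_{D+|X|}XVY,\qquad\quad U\sim_LV\ \Longrightarrow\ U\equiv_{L+C}V .$$

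The next lemma is standard; see [GR, §1].

**Lemma 2.1.** *If $w\in N_D$, then $\mathrm{IDiam}(w)\le 2D+2|w|+C$.*

*Proof.* Follow the proof of van Kampen's lemma. Start with a wedge of lollipops in which every vertex is within $D+O(1)$ of the base vertex, and freely reduce the boundary word.

If two consecutive cancelling edges do not form a closed path, they are folded together. If they form a closed path, one deletes the subdiagram they bound, which meets the rest in a single vertex. Neither operation increases the distance from a surviving vertex to the base vertex.

This yields a diagram for the reduced form of $w$. Attaching trees of depth at most $|w|$ gives a diagram for $w$. ∎

## 3. Proof of Theorem A

The relators $[r,zt]$, $[s,t]$, $[r,s]$ come from [BR], which builds on [B2]. They force fillings to travel exponentially far in the $t$-direction. The new feature of $G_1$ is that a whole loop can be carried that far while remaining short, provided it alternates only a few times between $r$ and $s$. A merging procedure will balance the number of alternations against the distance travelled.

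A *$Q$-word* is a word in the generators of $Q$. An *$r$-word* may also contain $r^{\pm1}$, and an *$s$-word* may instead contain $s^{\pm1}$. In this section, norms are taken in $Q$.

### 3.1. The group $Q$

Identify $\langle a_1,a_2,z,t\rangle$ with $\mathbb Z^4$. For $v\in\mathbb Z^4$ and $\lambda\in[0,1]$, let $\lfloor\lambda v\rfloor$ be the coordinatewise integer part. The following scaling argument is a version of the combing of semidirect products in [B1].

**Lemma 3.1.**

1. *If $q=fv$ with $f\in F(b,c)$, $v\in\mathbb Z^4$ and $\|q\|\le m$, then the coordinates of $v$ have absolute value at most $C^m$.*
2. *$\|\lfloor\lambda v\rfloor\|\le C\|v\|$ for all $v\in\mathbb Z^4$ and $\lambda\in[0,1]$.*
3. *$Q$ has linear FL.*
4. *$\|z^k\|=O(\log(|k|+2))$.*

*Proof.* Let $q_i=f_iv_i$, for $0\le i\le m$, be the vertices of an edge path starting at $1$.

* If the $i$th letter is $e\in\mathbb Z^4$, then $f_i=f_{i-1}$ and $v_i=v_{i-1}+e$.
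* If it is $f\in\{b,c\}^{\pm1}$, then $f_i=f_{i-1}f$ and $v_i=M_fv_{i-1}$, where $M_f$ is the matrix of $v\mapsto f^{-1}vf$.

This proves part 1.

Put $q_i(\lambda)=f_i\lfloor\lambda v_i\rfloor$. In the two cases, $q_{i-1}(\lambda)^{-1}q_i(\lambda)$ equals

$$\lfloor\lambda v_{i-1}+\lambda e\rfloor-\lfloor\lambda v_{i-1}\rfloor\qquad\text{or}\qquad f\cdot\big(\lfloor\lambda M_fv_{i-1}\rfloor-M_f\lfloor\lambda v_{i-1}\rfloor\big).$$

These elements lie in a fixed finite set. Applying this to a geodesic from $1$ to $v$ proves part 2.

Now suppose the path is closed, so that $q_0(\lambda)=q_m(\lambda)=1$. Decrease $\lambda$ from $1$ to $0$ in steps so small that every coordinate of every $\lfloor\lambda v_i\rfloor$ changes by at most $1$. In each step, move the vertices one at a time, keeping consecutive vertices joined by geodesics. Each move replaces a subword of bounded length by an equal word of bounded length. All the loops have length $O(m)$, and the last is a freely trivial word in $b,c$. This proves part 3.

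Let $\varphi_j$ be the Fibonacci numbers. Then $b^ja_1b^{-j}=a_1^{\varphi_{j-1}}a_2^{\varphi_j}$, so $[c,b^ja_1b^{-j}]=z^{\varphi_j}$. By part 2, $\|z^k\|=O(j)$ whenever $|k|\le\varphi_j$. This proves part 4. ∎

Fix a geodesic $Q$-word $\zeta_k$ for $z^k$. Put

$$R=\langle a_1,a_2,zt\rangle,\qquad S=\langle b,c,t\rangle=F(b,c)\times\langle t\rangle .$$

Note that $R\cap S=1$.

**Lemma 3.2.**

1. *Every $q\in Q$ with $\|q\|\le m$ equals $\beta z^k\alpha$, where $\beta$ is a word in $b,c,t$ of length at most $m$, $|k|\le C^m$, and $\alpha\in\langle a_1,a_2\rangle$ has norm $O(m)$.*
2. *If a $Q$-word $g$ with $|g|\le m$ represents an element of $R$, then $gr^{\pm1}g^{-1}\sim_{O(m)}r^{\pm1}$. The same holds for $S$ and $s$.*
3. *Every $r$-word or $s$-word $w$ that is null in $G_1$ satisfies $w\sim_{O(|w|)}1$.*

*Proof.* For part 1, obtain $\beta$ by deleting $a_1,a_2,z$ from a geodesic word for $q$. Then $\beta^{-1}q=z^k\alpha$, and the bounds follow from Lemma 3.1(1) and (4).

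In part 2, suppose first that $g$ represents an element of $S$. Then $g$ equals the word obtained from it by deleting $a_1,a_2,z$, and $s$ commutes with every letter of that word. Lemma 3.1(3) gives the claim.

Suppose $g$ represents an element of $R$. Then $g=\alpha(zt)^j$ with $|j|\le m$, $\alpha\in\langle a_1,a_2\rangle$ and $\|\alpha\|\le3m$. Varying $\lambda$ in $\lfloor\lambda\alpha\rfloor$ gives a sequence $1=\alpha_0,\dots,\alpha_N=\alpha$ of elements of norm $O(m)$ such that

$$\alpha_{i+1}=\alpha_ia_1^{\epsilon_i}a_2^{\delta_i},\qquad \epsilon_i,\delta_i\in\{0,\pm1\}.$$

Let $\gamma_i$ be a geodesic word for $\alpha_i$. Use Lemma 3.1(3) and the fact that $r$ commutes with $zt$, $a_1$ and $a_2$. Through words of length $O(m)$ we get

$$gr^{\pm1}g^{-1}\sim\gamma_Nr^{\pm1}\gamma_N^{-1}\sim\gamma_{N-1}r^{\pm1}\gamma_{N-1}^{-1}\sim\dots\sim r^{\pm1}.$$

For part 3, killing $s$ retracts $G_1$ onto the HNN extension of $Q$ in which $r$ centralises $R$. By Britton's lemma, a null $r$-word involving $r$ has a subword $r^{\epsilon}gr^{-\epsilon}$, where $g$ is a $Q$-word representing an element of $R$. Part 2 lets us replace this subword by $g$, which shortens the word. Repeat, and finish with Lemma 3.1(3). The argument for $s$-words is the same. ∎

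### 3.2. Carrying a loop in the $t$-direction

Let $W=W_1\cdots W_p$, with $p\ge1$, where each factor is an $r$-word designated *type $r$* or an $s$-word designated *type $s$*. Let $W(k)$ be obtained by replacing every factor $U$ of type $r$ by $\zeta_k^{-1}U\zeta_k$. Thus $W(0)=W$.

**Lemma 3.3.** *$W\approx_LW(k)$ with $L=|W|+O(p\log(|k|+2))$.*

*Proof.* It suffices to join $W(j)$ to $W(j+1)$ within this bound whenever $|j|,|j+1|\le|k|$. Append $t^{-1}t$ to $W(j)$ and permute cyclically to get $tW(j)t^{-1}$. Now move the first $t$ to the right, one factor at a time.

The letter $t$ commutes with every letter of a factor of type $s$. The word $zt$ commutes with every letter of a factor $U$ of type $r$. Hence, using $O(\log(|k|+2))$ extra letters,

$$t\,\zeta_j^{-1}U\zeta_j\ \sim\ \zeta_j^{-1}z^{-1}(zt)U\zeta_j\ \sim\ \zeta_j^{-1}z^{-1}U(zt)\zeta_j\ \sim\ \zeta_{j+1}^{-1}U\zeta_{j+1}\,t .$$

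We arrive at $W(j+1)tt^{-1}$ and cancel the last two letters. ∎

Let $\sigma(W)$ be the least number of factors in a factorisation of $W$ into $r$-words and $s$-words.

**Lemma 3.4.** *Let $g,h$ be $Q$-words of length at most $m$, let $\epsilon,\delta=\pm1$, and let $X,Y$ be any words. Then*

$$X\,(gr^\epsilon g^{-1})(hs^\delta h^{-1})\,Y\ \approx_L\ X\,(hs^\delta h^{-1})(gr^\epsilon g^{-1})\,Y,$$

*where*

$$L=|X|+|Y|+O\big(m(\sigma(X)+\sigma(Y)+1)\big).\tag{3}$$

*Proof.* Write $h^{-1}g=\beta z^k\alpha$ as in Lemma 3.2(1), and put $e=h\beta$. Then $|e|\le3m$ and $\log(|k|+2)=O(m)$. By Lemmas 3.1(3) and 3.2(2),

$$gr^\epsilon g^{-1}\sim_{O(m)}e\zeta_kr^\epsilon\zeta_k^{-1}e^{-1},\qquad hs^\delta h^{-1}\sim_{O(m)}es^\delta e^{-1}.$$

So it suffices to join

$$W=X\cdot e\cdot(\zeta_kr^\epsilon\zeta_k^{-1})\cdot s^\delta\cdot e^{-1}\cdot Y\qquad\text{to}\qquad W'=X\cdot e\cdot s^\delta\cdot(\zeta_kr^\epsilon\zeta_k^{-1})\cdot e^{-1}\cdot Y .$$

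Give the bracketed factor type $r$, and give $e^{\pm1}$ and $s^\delta$ type $s$. Factor $X$ and $Y$ minimally, in the same way in both words.

In $W(k)$ and $W'(k)$, the bracketed factor freely reduces to $r^\epsilon$. After this reduction, the two words differ only by interchanging the adjacent letters $r^\epsilon$ and $s^\delta$. Lemma 3.3 therefore gives

$$W\approx_LW(k)\sim_LW'(k)\approx_LW'.\qquad ∎$$

**Lemma 3.5.** *Let $U$ be an $r$-word and $V$ an $s$-word, both of length at most $m$. Suppose that each becomes freely trivial when its letters $r^{\pm1}$ or $s^{\pm1}$ are deleted. Then for all $X,Y$ we have $XUVY\approx_LXVUY$, with $L$ as in (3).*

*Proof.* The word $U$ is freely equal to $U_1\cdots U_p$, where $U_i=g_ir^{\epsilon_i}g_i^{-1}$. Here $g_i$ is the prefix of $U$ before its $i$th $r$-letter, with all $r$-letters deleted.

A product $U_i\cdots U_{i'}$ is freely equal to $g_iZg_{i'}^{-1}$, where $Z$ is a subword of $U$. Its free reduction, which we denote by $\langle\!\langle U_i\cdots U_{i'}\rangle\!\rangle$, is thus an $r$-word of length at most $3m$. Decompose $V$ as $V_1\cdots V_l$ in the same way.

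Move $U_p$ past $V_1,\dots,V_l$ in turn, then do the same with $U_{p-1}$, and so on. Before interchanging $U_i$ and $V_j$, use free reductions and expansions to put the current word in the form

$$X\,\langle\!\langle U_1\cdots U_{i-1}\rangle\!\rangle\langle\!\langle V_1\cdots V_{j-1}\rangle\!\rangle\ U_iV_j\ \langle\!\langle V_{j+1}\cdots V_l\rangle\!\rangle\langle\!\langle U_{i+1}\cdots U_p\rangle\!\rangle\,Y .$$

The words on the two sides of $U_iV_j$ have total length at most $|X|+|Y|+12m$. Their values of $\sigma$ sum to at most $\sigma(X)+\sigma(Y)+4$. So Lemma 3.4 performs every interchange within the required bound. ∎

### 3.3. FFL is linear

For a word $u$, define three words by deleting letters:

* $u_r$ is $u$ with all $s^{\pm1}$ deleted;
* $u_s$ is $u$ with all $r^{\pm1}$ deleted;
* $u_0$ is $u$ with both deleted.

Put $\nu(u)=u_su_0^{-1}u_r$. Then $|\nu(u)|\le3|u|$ and $\sigma(\nu(u))\le2$. If $u$ is a single letter, then $\nu(u)$ is freely equal to $u$. Moreover,

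$$\nu(u)\nu(v)=u_s\,(u_0^{-1}u_r)(v_sv_0^{-1})\,v_r,\qquad \nu(uv)=u_s\,(v_sv_0^{-1})(u_0^{-1}u_r)\,v_r .\tag{4}$$

The two bracketed words satisfy the hypotheses of Lemma 3.5.

Let $w$ be null, of length $n\ge1$. Cut $w$ into consecutive blocks of length $2^j$, the last possibly shorter. Let $w^{(j)}$ be obtained by replacing each block $u$ by $\nu(u)$. Then $w\sim_{3n}w^{(0)}$.

While $2^j<n$, pass from $w^{(j)}$ to $w^{(j+1)}$ by merging pairs of blocks one pair at a time, using (4) and Lemma 3.5. In each application,

$$m=2^{j+1},\qquad |X|+|Y|\le3n,\qquad \sigma(X)+\sigma(Y)\le2\lceil n/2^j\rceil\le4n/2^j .$$

The bound (3) is therefore $O(n)$, uniformly in $j$. Hence

$$w\approx_{O(n)}\nu(w)=w_sw_0^{-1}w_r .$$

Killing $r$, or $s$, or both, defines an endomorphism of $G_1$. So $w_s$, $w_r$ and $w_0$ are null, and Lemma 3.2(3) removes them. Thus $\mathrm{FFL}(w)=O(n)$.

### 3.4. Diameter is exponential

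Let $k=2^n$ and $w_n=[\zeta_kr\zeta_k^{-1},s]$. This word has length $O(n)$. It is null because $z^krz^{-k}=t^{-k}rt^k$, and both $r$ and $t$ commute with $s$.

Let $\Omega$ be the free group with basis

$$\{r_{qR}:qR\in Q/R\}\sqcup\{s_{qS}:qS\in Q/S\}.$$

The group $Q$ acts on this basis by left translation. Map the free group on the generators of $G_1$ to $\Omega\rtimes Q$ by $r\mapsto r_R$, $s\mapsto s_S$, and the natural map on the generators of $Q$. Every relator except $[r,s]$ is killed. Since $z^kR=t^{-k}R$, the word $w_n$ maps to $[r_{t^{-k}R},s_S]$.

Any van Kampen diagram for $w_n$ gives a free equality

$$w_n=\prod_iu_i\rho_i^{\pm1}u_i^{-1},$$

where the $\rho_i$ are relators and the $u_i$ label paths in the diagram from the base vertex. If $u_i$ maps to $\omega q$ with $\omega\in\Omega$ and $q\in Q$, then $u_i[r,s]u_i^{-1}$ maps to $\omega[r_{qR},s_{qS}]\omega^{-1}$.

Retract $\Omega$ onto the free group on $r_{t^{-k}R}$ and $s_S$ by killing the other basis elements. The image of $w_n$ survives. The element $\omega[r_{qR},s_{qS}]\omega^{-1}$ dies unless

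$$q\in t^{-k}R\cap S=\{t^{-k}\}.$$

So some $u_i$ has $t$-exponent sum $-k$. The $t$-exponent sum is a homomorphism $G_1\to\mathbb Z$, so the endpoint of this path is at distance at least $k$ from the base vertex. Therefore $\mathrm{IDiam}(w_n)\ge2^n$.

By (1) and §3.3,

$$2^n\preceq\mathrm{IDiam}\le\mathrm{FL}\preceq\mathrm{Area}\preceq2^n .$$

This proves Theorem A. ∎

## 4. Proof of Theorem B

The mechanism is as follows. The elements $[c,x^iax^{-i}]$, for $0\le i\le2^n$, are represented by words $\gamma_i$ of length $O(n)$. Modulo relations with fillings of small diameter, $\gamma_{i+1}=\gamma_i^2$. Squaring a based loop doubles the area of a filling but does not increase distances to the basepoint. After $2^n$ squarings the diameter is still $O(n)$, and a central extension shows that area $2^{2^n}$ is unavoidable.

The alphabets $A_1,A_2$ and the letter $\tau$ supply the necessary commutation relations with small diameter. They form a variant of Higman's rope trick [H], applied to a fibre product in the style of Mihailova [M].

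### 4.1. Auxiliary groups

Let

$$\Gamma=\langle x,y,c\mid yxy^{-1}=x^2\rangle=BS(1,2)*\langle c\rangle .$$

In this section, norms are taken in $\Gamma$. A *$\Gamma$-word* is a word in $x,y,c$, and an *$A$-word* is a word in $a,x,y,c$.

The group $BS(1,2)$ is asynchronously combable [E, §7.4], and so has linear FL [Ge2, Theorem 3.1]. Hence $\Gamma$ has linear FL: repeatedly remove subwords $c^\epsilon uc^{-\epsilon}$ in which $u$ is a null word in $x,y$.

Let $\mathcal W=\mathbb Z\wr\Gamma=\mathbb Z\Gamma\rtimes\Gamma$, and let $\{e_g\}_{g\in\Gamma}$ be the basis of $\mathbb Z\Gamma$. Evaluate $A$-words in $\mathcal W$ by sending $a$ to $e_1$.

For an $A$-word $w$, let $\bar w$ be $w$ with all letters $a^{\pm1}$ deleted. The *position* of the displayed letter in $w=Xa^\epsilon Y$ is the element of $\Gamma$ represented by $\bar X$. If the $a$-letters of $w$ have exponents $\epsilon_i$ and positions $p_i$, then $w$ represents $(\xi(w),\bar w)\in\mathcal W$, where

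$$\xi(w)=\sum_i\epsilon_ie_{p_i}.$$

Let $I\le\mathbb Z\Gamma$ be spanned by all $e_{gx}-2e_g$ and $e_{gc}-e_g$. It is a left submodule. Define

$$H=(\mathbb Z\Gamma/I)\rtimes\Gamma,\qquad \widetilde H=\frac{\mathbb Z\Gamma\oplus\mathbb Zz}{\langle\, e_{gx}-2e_g,\ \ e_{gc}-e_g-z\ :\ g\in\Gamma\,\rangle}\rtimes\Gamma ,$$

where $\Gamma$ fixes $z$. Then $z$ is central in $\widetilde H$, and $\widetilde H/\langle z\rangle=H$. There are natural maps $\mathcal W\to\widetilde H\to H$.

Let $T$ be the graph with vertex set $\Gamma$ and edges $g\to gx$ and $g\to gc$. It is a forest, because $x$ and $c$ freely generate a free subgroup. Hence there is a function $f:\Gamma\to\mathbb Q$ with

$$f(gx)=2f(g),\qquad f(gc)=f(g)+1\qquad\text{for all }g .$$

The additive map $e_g\mapsto f(g)$, $z\mapsto1$ kills the module relations of $\widetilde H$. Thus **$z$ has infinite order in $\widetilde H$**.

Let $E=F(A_1)\times F(A_2)$. It has linear FL: sort the letters and freely reduce. Let $\Phi=F(x,y,c)$, and let $\pi_i:F(A_i)\to\Phi$ kill $a_i$ and drop subscripts. Put

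$$\Lambda=\{(u_1,u_2)\in E:\pi_1(u_1)=\pi_2(u_2)\}.$$

Call $a_1,\ a_2,\ x_1x_2,\ y_1y_2,\ c_1c_2$ and their inverses *$\Lambda$-letters*, and call their products *$\Lambda$-words*. If $u$ is a $\Gamma$-word or a word over one $A_i$, let $\hat u$ be the $\Lambda$-word obtained by replacing $x$ or $x_i$ by $x_1x_2$, and likewise for $y$ and $c$.

For a $\Lambda$-word $\omega$, let $\psi(\omega)$ be the $A$-word obtained by the substitution

$$a_1\mapsto a,\quad a_2\mapsto a,\quad x_1x_2\mapsto x,\quad y_1y_2\mapsto y,\quad c_1c_2\mapsto c .$$

**Lemma 4.1.** *An element of $\Lambda$ represented by a word of length $\ell$ over $A_1\cup A_2$ is a product of at most $2\ell$ $\Lambda$-letters. The substitution $\psi$ induces a homomorphism $\Lambda\to\mathcal W$.*

*Proof.* If $\pi_1(u_1)=\pi_2(u_2)=g$, then

$$(u_1,u_2)=\hat u_1\,\hat g^{-1}\,\hat u_2 .$$

Taking $u_1,u_2,g$ reduced proves the first claim.

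Next, $\Lambda=(\ker\pi_1\times\ker\pi_2)\rtimes\Phi$, with $\Phi$ embedded diagonally. The group $\ker\pi_i$ is free on the elements $\hat ga_i\hat g^{-1}$, for $g\in\Phi$. Send $\hat ga_i\hat g^{-1}$ to $e_g$, where $g$ is read in $\Gamma$. Since $\mathbb Z\Gamma$ is abelian, this defines a homomorphism on $\ker\pi_1\times\ker\pi_2$. It is equivariant with respect to $\Phi\to\Gamma$, so it extends to $\Lambda$. ∎

We also write $\psi$ for the induced maps to $\widetilde H$ and $H$. Form the HNN extensions

$$G^*=\langle\, E\times H,\ \tau\mid\tau(\lambda,1)\tau^{-1}=(\lambda,\psi(\lambda)),\ \ \lambda\in\Lambda\,\rangle,$$

$$\widetilde G=\langle\, E\times\widetilde H,\ \tau\mid\tau(\lambda,z^j)\tau^{-1}=(\lambda,\psi(\lambda)z^j),\ \ \lambda\in\Lambda,\ j\in\mathbb Z\,\rangle .$$

The maps between the associated subgroups are injective homomorphisms; for $\widetilde G$ this uses the centrality of $z$. All relators of $G_2$ hold in $G^*$. In $\widetilde G$, the element $z$ is central and has infinite order.

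### 4.2. Area is at least doubly exponential

We use the central extension method of [BMS]. In $\widetilde G$, the relator $cac^{-1}a^{-1}$ evaluates to $z$, and every other relator of $G_2$ evaluates to $1$. So a null word of area $K$ evaluates to $z^j$ with $|j|\le K$.

The word $u_n=y^nxy^{-n}$ represents $x^N$, where $N=2^n$. Put

$$v_n=[c,\,u_nau_n^{-1}].$$

This word has length $8n+8$. It is null in $G_2$, because $u_nau_n^{-1}$ equals a power of $a$. In $\widetilde H\le\widetilde G$ it evaluates, in additive notation, to

$$e_{cx^N}-e_{x^N}=2^N(e_c-e_1)=2^Nz .$$

Therefore

$$\mathrm{Area}(8n+8)\ge2^{2^n}.\tag{5}$$

### 4.3. Diameter is linear

From now on, $\sim$, $\equiv$ and $N_D$ refer to the presentation of $G_2$. For a $\Gamma$-word $u$, write $a(u)=uau^{-1}$.

Let $\omega$ be a $\Lambda$-word. Moving $\tau$ past one $\Lambda$-letter at a time, and then sorting the letters, gives

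$$\tau\omega\tau^{-1}\sim_{O(|\omega|+1)}\omega\,\psi(\omega).\tag{6}$$

We treat in turn the words that are trivial in $\mathcal W$, in $H$, and in $G^*$.

**Lemma 4.2.** *If an $A$-word $w$ is trivial in $\mathcal W$, then $w\sim_{O(|w|)}1$.*

*Proof.* For a $\Gamma$-word $u$, the $\Lambda$-word $\omega=[a_1,\hat ua_2\hat u^{-1}]$ is trivial in $E$, and $\psi(\omega)=[a,a(u)]$. By (6), through words of length $O(|u|+1)$,

$$[a,a(u)]\ \sim\ \omega\psi(\omega)\ \sim\ \tau\omega\tau^{-1}\ \sim\ 1 .$$

So $a^{\pm1}$ and $a(u)^{\pm1}$ can be interchanged using $O(|u|+1)$ extra letters.

Suppose $w$ contains an $a$-letter. Since $\xi(w)=0$, two $a$-letters have opposite exponents and the same position. Thus $w$ has a subword $a^\epsilon Ua^{-\epsilon}$ with $\bar U$ trivial in $\Gamma$. For each factorisation $U=PP'$, consider the word

$$P\,(\bar P^{-1}a^\epsilon\bar P)\,P'a^{-\epsilon}.$$

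Extending $P$ by one letter changes this word either by a free equality or by one of the interchanges above. When $P=U$, remove $\bar U$ and $\bar U^{-1}$ using the linear FL of $\Gamma$, and cancel $a^\epsilon a^{-\epsilon}$.

We have replaced $a^\epsilon Ua^{-\epsilon}$ by the shorter word $U$, through words of length $O(|w|)$. Repeat until only a null $\Gamma$-word remains, and remove that word. ∎

Since $T$ is a forest, we can fix a *height* function $\eta:\Gamma\to\mathbb Z$ with

$$\eta(gx)=\eta(g)+1,\qquad \eta(gc)=\eta(g).$$

Call $g,h\in\Gamma$ *linked* if they lie in the same component of $T$, have the same height, and no vertex of the $T$-geodesic between them is higher. Every vertex is linked to itself.

**Lemma 4.3.** *Suppose $g,h$ lie in the same component of $T$ and $\|g\|,\|h\|\le m$. Then every vertex $p$ of the $T$-geodesic between them has $\|p\|\le9m$.*

*Proof.* Binary expansion gives $\|x^j\|\le3\log_2|j|+1$ for $j\ne0$. The action of $BS(1,2)$ on $\mathbb R$, in which $x$ adds $1$ and $y$ doubles, gives $\|x^k\|\ge\log_2|k|$ for $k\neq0$. Hence $\|x^j\|\le4\|x^k\|$ whenever $|j|\le|k|$.

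The element $g^{-1}p$ is represented by a prefix of the reduced word in $x,c$ for $g^{-1}h$. The norm in a free product is the sum of the norms of the syllables. So $\|g^{-1}p\|\le4\|g^{-1}h\|\le8m$. ∎

The next lemma is the key step. Its induction can have exponentially many stages, but the parameter $D$ never increases.

**Lemma 4.4.** *If $\Gamma$-words $u,v$ of length at most $m$ represent linked elements, then $a(u)a(v)^{-1}\in N_{O(m)}$.*

*Proof.* Let $J$ be the $T$-geodesic between the two elements. For each vertex $p$ of $J$, choose a representing $\Gamma$-word $u_p$ of length at most $9m$. Put

$$B_p=a(u_p),\qquad d(p,q)=B_pB_q^{-1}.$$

There is a single $D=O(m)$ such that $N_D$ contains all of the following words:

* (i) $B_{pc}B_p^{-1}$, for each edge $p\to pc$ of $J$;
* (ii) $B_{px}B_p^{-2}$, for each edge $p\to px$ of $J$;
* (iii) $B_p^2B_q^{-2}\,d(p,q)^{-2}$, for all vertices $p,q$ of $J$.

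For (i) and (ii), use the linear FL of $\Gamma$ together with $cac^{-1}=a$ or $xax^{-1}=a^2$. The words in (iii) have length $O(m)$ and are trivial in $\mathcal W$, so Lemma 4.2 applies.

We show that $d(p,q)\in N_D$ for all linked vertices $p,q$ of $J$, by induction on their distance in $T$. Distance $0$ is trivial, and distance $1$ follows from (i).

Suppose the distance is at least $2$. If some vertex $o$ strictly between $p$ and $q$ has their height, then $d(p,q)=d(p,o)d(o,q)$, which lies in $N_D$ by induction.

Otherwise, all vertices strictly between them are lower. Let $p',q'$ be the neighbours of $p,q$ on the geodesic between them. Then $p=p'x$ and $q=q'x$, and $p',q'$ are linked. In the free group,

$$d(p,q)=\big(B_pB_{p'}^{-2}\big)\cdot\big(B_{p'}^2B_{q'}^{-2}d(p',q')^{-2}\big)\cdot d(p',q')^2\cdot\big(B_qB_{q'}^{-2}\big)^{-1}.$$

All four factors lie in the subgroup $N_D$, by (ii), (iii) and induction.

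Finally, take $p,q$ to be the endpoints of $J$, and replace $u_p,u_q$ by $u,v$ using the linear FL of $\Gamma$. ∎

**Lemma 4.5.** *If an $A$-word $w$ of length $n\ge1$ is trivial in $H$, then $w\in N_{O(n)}$.*

*Proof.* The hypothesis says that $\bar w$ is trivial in $\Gamma$ and $\xi(w)\in I$.

*Claim: if $w$ contains an $a$-letter, then two different $a$-letters of $w$ have linked positions.*

Among the positions of the $a$-letters, let $p$ be one of least height $h$. Let $\Sigma$ be the component containing $p$ of the subgraph of $T$ spanned by the vertices of height at most $h$. Define an additive map $\chi:\mathbb Z\Gamma\to\mathbb Q/\mathbb Z$ by

$$\chi(e_g)=\begin{cases}2^{\eta(g)-h-1}&\text{if } g\in\Sigma,\\ 0&\text{otherwise.}\end{cases}$$

This map clearly kills the generators of $I$ given by edges with both ends, or neither end, in $\Sigma$. An edge with exactly one end in $\Sigma$ has the form $g\to gx$, with $g\in\Sigma$ and $\eta(g)=h$. For such an edge, $\chi(e_{gx}-2e_g)=-1=0$ in $\mathbb Q/\mathbb Z$. Thus $\chi(\xi(w))=0$.

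By the minimality of $h$, an $a$-letter contributes $1/2$ to $\chi(\xi(w))$ if its position is linked to $p$, and contributes $0$ otherwise. So the number of $a$-letters with position linked to $p$ is even. It is also positive, which proves the claim.

Write $w=Xa^\epsilon Ya^\delta Z$, where the positions $u=\bar X$ and $v=\bar X\bar Y$ are linked. Define words $w'$ and $\theta$ as follows.

* If $\delta=-\epsilon$, put
$$w'=XYZ,\qquad \theta=\big(a(u)a(v)^{-1}\big)^{\epsilon}.$$
* If $\delta=\epsilon$, put
$$w'=X\,xa^\epsilon x^{-1}\,YZ,\qquad\theta=\big(a(u)a(v)^{-1}\big)^{-\epsilon}\big(u\,xax^{-1}a^{-2}\,u^{-1}\big)^{-\epsilon}.$$

The difference $\xi(w)-\xi(w')$ is $\epsilon(e_u-e_v)$ in the first case and $\epsilon(e_u+e_v-e_{ux})$ in the second. In both cases it equals $\xi(\theta)$, which lies in $I$.

So $w'$ is trivial in $H$, and $w(w')^{-1}\theta^{-1}$ is a word of length $O(|w|)$ that is trivial in $\mathcal W$. Lemma 4.4 gives $\theta\in N_{O(|w|)}$. Lemma 4.2 then gives $w\equiv_{O(|w|)}w'$.

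The word $w'$ has fewer $a$-letters than $w$, and $|w'|\le|w|+1$. After at most $n$ such steps, all on words of length at most $2n$, we reach a null $\Gamma$-word. That word lies in $N_{O(n)}$. Since $\equiv_D$ is transitive, so does $w$. ∎

**Proposition 4.6.** *Every null word $w$ of $G_2$ of length $n\ge1$ lies in $N_{O(n)}$.*

*Proof.* For a word $U$ without $\tau^{\pm1}$, let $U_E$ be the word formed by its letters from $(A_1\cup A_2)^{\pm1}$, which we call *$E$-letters*. Let $U_A$ be the word formed by the remaining letters. Then $U\sim_{O(|U|)}U_EU_A$.

The word $w$ is trivial in $G^*$. We remove its $\tau$-letters in pairs, keeping the word trivial in $G^*$ and maintaining the following property.

> The current word is obtained from $w$ by replacing some disjoint subwords $Z$ by words $Z'$ without $\tau^{\pm1}$, where $|Z'|\le3|Z|$ and $Z'$ has the same number of $E$-letters as $Z$.

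In particular, the current word always has length at most $3n$.

Suppose it contains a $\tau$-letter. By Britton's lemma, it has a subword $\tau^\epsilon U\tau^{-\epsilon}$ in which $U$ has no $\tau$-letters and represents an element of the relevant associated subgroup. In either case $U_E$ represents an element of $\Lambda$. By Lemma 4.1, $U_E$ is equal in $E$ to a product $\omega$ of at most $2|U_E|$ $\Lambda$-letters.

In the next two displays, $\equiv$ means $\equiv_{O(n)}$. We use Lemma 4.5, equation (6), and the linear FL of $E$.

If $\epsilon=1$, then $U_A$ is trivial in $H$, and

$$\tau U\tau^{-1}\equiv\tau\omega\tau^{-1}\equiv\omega\psi(\omega)\equiv U_E\,\psi(\omega).$$

If $\epsilon=-1$, then $U_A=\psi(\omega)$ in $H$, and

$$\tau^{-1}U\tau\equiv\tau^{-1}\omega\psi(\omega)\tau\equiv\omega\equiv U_E .$$

Replace $\tau^\epsilon U\tau^{-\epsilon}$ by the right-hand side.

The two $\tau$-letters removed are original letters of $w$. They are the ends of a subword $Z$ of $w$, and each previously replaced subword is either inside $Z$ or disjoint from it. So $Z$ has exactly $|U_E|$ $E$-letters. The new word has the same number of $E$-letters, and its length is at most $3|U_E|\le3|Z|$. The property is therefore preserved.

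The prefix before the replaced subword has length at most $3n$. So every replacement preserves the $\equiv_D$-class of the whole word, for one fixed $D=O(n)$.

We end with a word $U$ without $\tau$-letters, of length at most $3n$, that is trivial in $E\times H$. Then $U_E\in N_{O(n)}$ because $E$ has linear FL, and $U_A\in N_{O(n)}$ by Lemma 4.5. ∎

### 4.4. Conclusion

Proposition 4.6 and Lemma 2.1 give $\mathrm{IDiam}(n)\simeq n$. By (2), it follows that $\mathrm{Area}(n)\preceq2^{2^n}$ and $\mathrm{FL}(n)\preceq2^n$.

By (5), $\mathrm{Area}(n)\simeq2^{2^n}$. The inequality $\mathrm{Area}\le C^{\mathrm{FFFL}}$ in (1) then gives

$$2^n\preceq\mathrm{FFFL}(n)\le\mathrm{FFL}(n)\le\mathrm{FL}(n)\preceq2^n .$$

This proves Theorem B. ∎
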